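# Character varieties and the Selmer groups of Hecke characters

Claude

*Autonomous unpublished manuscript*

Coates and Wiles ([CW]) and Rubin ([Ru2]) used elliptic units to bound the Selmer groups of Hecke characters of an imaginary quadratic field. When $p$ does not split, the relevant $p$-adic $L$-function is not a measure. It is a function on the curve of locally $L$-analytic characters constructed by Schneider and Teitelbaum ([ST]), who raised the problem of connecting their theory with Iwasawa modules. Kings and Sprang ([KS]) have now constructed such $L$-functions for all totally imaginary fields. For these fields, however, no analogue of the elliptic units is known.

In this paper we show that the geometry of character varieties determines the dimensions of almost all these Selmer groups, without any Euler system or $L$-function. Let $F$ be a totally imaginary field of degree $2g$ and let $p\ge5$ be unramified in $F$. We assume throughout that

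$$F\text{ is Galois over }\mathbf Q,\quad\text{or }F\text{ is a CM field},\quad\text{or }p\text{ is inert in }F.$$

Let $\Gamma\cong\mathbf Z_p^r$ be the Galois group of the compositum of all $\mathbf Z_p$-extensions of $F$. A property holds for *almost all* finite order characters $\chi$ of $\Gamma$ if both of the following are true.

- It fails for only $o(p^{rn})$ characters of order dividing $p^n$.
- In the space $\mathbf P^{r-1}(\mathbf Q_p)$ of $\mathbf Z_p$-extensions of $F$ there is an open subset of full measure, on each member of which it fails only finitely often.

Let $\lambda$ be an algebraic Hecke character of $F$, viewed as a $p$-adic Galois character with Hodge–Tate weights $k_\sigma$, for $\sigma:F\to\overline{\mathbf Q}_p$. The cyclotomic character $\chi_{\rm cyc}$ has weight $1$. Our main result is the following.

**Theorem:** *Suppose that at every prime above $p$ at most half of the $k_\sigma$ are positive, or that at every prime above $p$ at least half of them are positive. Then for almost all $\chi$*
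$$\dim H^1_f(F,\lambda\chi)=\max\bigl(0,\ \#\{\sigma:k_\sigma>0\}-g\bigr).$$
*If $p$ is inert in $F$, the number of exceptions of order dividing $p^n$ is $O(p^{(r-1)n})$.*

There is no condition on the conductor or the residual character of $\lambda$. The hypothesis on the weights holds for *every* $\lambda$ if the primes above $p$ in the maximal CM subfield of $F$ are fixed by complex conjugation, or if $F$ has no CM subfield.

When the motivic weight of $\lambda$ is not $-1$, the right hand side is the order of vanishing predicted by Bloch and Kato ([BK]). So we obtain the rank part of their conjecture for almost all twists. In the central case we obtain vanishing of the Selmer group.

We give two applications (Section 6). For a CM abelian variety with supersingular reduction above $p$, almost all $\chi$-parts of the Mordell–Weil group and of the $p$-primary Tate–Shafarevich group are finite. We also prove that partial $p$-adic regulators are almost always nonzero. The method does not cover ordinary primes or a prescribed $\mathbf Z_p$-extension, and it does not prove the non-vanishing of central $L$-values.

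Earlier work beyond imaginary quadratic fields includes that of Hida–Tilouine ([HT]) and Hsieh ([Hsi]) on CM fields at ordinary primes. Self-dual characters of CM fields in anticyclotomic towers are treated by automorphic methods in [BHTY]. The rank bounds of [LP] and [DR] at supersingular primes assume that signed Selmer groups are cotorsion.

The proof has three steps. We first show (Sections 1–3) that, near the boundary of the space of characters of an unramified local field of degree $d$, the first Galois cohomology splits into $d$ analytically varying lines. The Bloch–Kato subspace is a sum of some of these lines, chosen according to the conductor modulo $d$. For $d=2$ the same alternation appears in Rubin's decomposition of anticyclotomic local units ([Ru1], [BKO], [BKNO]), which rests on self-duality.

The central step (Section 4) is to continue one line along a hypersurface on which one weight is constant, that is, along a translate of a character variety in the sense of [ST] and [KS]. On the way from one conductor to the next, the line changes places with its neighbour. Hence all subsets of a given size are in the same position relative to global cohomology. Finally, transcendence theory provides one subset in general position (Section 5).

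The local estimates use the method of Tate and Sen ([Tat], [BC]). That there should be $d$ lines was suggested by Fargues's description of divisors on the Fargues–Fontaine curve ([Far]) and its use in [BHHMS], where our coordinates $Y_\sigma$ appear in characteristic $p$. Section 4 is modelled on Harris's uniform position principle ([Har]).

We fix $\overline{\mathbf Q}\subset\overline{\mathbf Q}_p\subset C=\mathbf C_p$, with valuation $v(p)=1$. The coefficient field $E$ is a sufficiently large finite extension of $\mathbf Q_p$, with ring of integers $o$ and prime element $\varpi$. Analytic spaces are Berkovich spaces, and classical points are $\overline{\mathbf Q}_p$-points.

## 1. Preliminaries on period rings

In Sections 1–3, $L/\mathbf Q_p$ is unramified of degree $d$, with residue field $k$ and Frobenius $\varphi$. We put $H=\ker\chi_{\rm cyc}\subset G_L$ and fix $\gamma\in G_L$ with $\chi_{\rm cyc}(\gamma)=1+p$.

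Let $C^\flat$ be the tilt of $C$, with its multiplicative surjection $x\mapsto x^\sharp$ onto $C$ and its valuation $v(x)=v(x^\sharp)$. For $\rho>0$ define a valuation on $W(o_{C^\flat})[1/p,1/[p^\flat]]$ by
$$v_\rho\Bigl(\sum p^n[x_n]\Bigr)=\min_n\,(n+\rho\,v(x_n)).$$
If $v(x),v(y)\ge a$, then
$$v((x+y)^\sharp-x^\sharp-y^\sharp)\ge1+a,\qquad v_\rho([x+y]-[x]-[y])\ge1+\rho a.\tag{1}$$

For $J=[\rho_1,\rho_2]$ let $B_J$ be the completion with respect to the $v_\rho$, $\rho\in J$. Frobenius is an isometric isomorphism $B_{pJ}\to B_J$. Put $J^+=[\rho_1,p\rho_2]$. We use two facts about the Fargues–Fontaine curve ([FF]; see also [KL] §§6.2–6.3).

**(a)** The following sequence, which computes the cohomology of the structure sheaf, is exact:
$$0\to\mathbf Q_p\to B_{J^+}\xrightarrow{\ \partial\ }B_J\to0,\qquad\partial b=b|_J-\varphi(b|_{pJ}).$$

**(b)** Suppose $\rho<p^{-n}<p\rho$, and let $\mathbf t$ be the cyclotomic period. Then $B_e=B_{\rm cris}^{\varphi=1}$ lies in $B_{[\rho,p\rho]}[1/\mathbf t]$, and $\varphi^{-n}$ identifies the $\mathbf t$-adic completion of $B_{[\rho,p\rho]}$ with $B_{\rm dR}^+$.

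From now on $J\subset(0,1/10]$. Let $A$ be a reduced $E$-affinoid algebra with spectral valuation $v$. For an embedding $\sigma:L\to E$ put
$$M_\sigma=A\,\widehat\otimes_{\sigma,L}\,B_J,\qquad w(m)=\min_{\rho\in J}v_\rho(m)/\rho,$$
where $v_\rho$ now denotes the tensor product valuation. The function $w$ is Galois invariant, defines the topology, and satisfies $w(mm')\ge w(m)+w(m')$. In Sections 1–3 we write $O(a)$ for an element with $w\ge a$, or for an operator which raises $w$ by at least $a$.

The algebra $A$ has an orthogonal basis over $L$. Hence $M_\sigma^H=A\widehat\otimes B_J^H$, and $v_\rho$-estimates for $L$-linear operators pass to their $A$-linear extensions.

**Lemma 1.1:** *Let $\epsilon>0$. A continuous cocycle $H\to M_\sigma$ which is $O(a)$ is the coboundary of an element $O(a-\epsilon)$. If $a>\epsilon$, a continuous cocycle $H\to M_\sigma^\times$ which is $1+O(a)$ is the coboundary of an element $1+O(a-\epsilon)$.*

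Proof: This is the usual almost étale descent (compare [BC] §3.2). Let $H'\subset H$ be open and normal. Choose $x\in(C^\flat)^{H'}$ of trace $1$. Replacing it by a $p$-power root, we may assume $v(x)>-\min(\epsilon,1)$. By (1), $\alpha=[x]/{\rm Tr}[x]\in B_J^{H'}$ has trace $1$ and is $O(-\epsilon)$.

Given an additive cocycle $f=O(a)$, take $H'$ so small that $f|H'=O(a+1+\epsilon)$. Then $m=\sum_{h\in H/H'}h(\alpha)f(h)$ is $O(a-\epsilon)$, and $f+dm=O(a+1)$. Now iterate. The same sum works for a multiplicative cocycle. ∎

The same averaging shows that the Teichmüller lifts of elements of $\widetilde{\mathbf E}=(C^\flat)^H$ span a dense $L$-subspace of $B_J^H$.

**Lemma 1.2:** *There are $A$-linear operators $R=O(-1/4)$ and $Q=O(-1/2)$ on $M_\sigma^H$ such that*

*i. $(\gamma-1)R$ and $R(\gamma-1)$ are $O(3/4)$;*

*ii. $(\gamma-1)Q$ and $Q(\gamma-1)$ are $1-R+O(1)$.*

Proof: We first work in characteristic $p$. Let $\varepsilon=(1,\zeta_p,\dots)$ and $X=\varepsilon^{1/p}-1$, so that $v(X)=1/(p-1)\le1/4$. Put $X_m=X^{1/p^m}$ and $\mathbf E_m=k((X_m))$. Since $\gamma X_m=X_m+X_m^p+X_m^{p+1}$, the operator $\gamma-1$ raises valuations on $\mathbf E_m$ by at least $(p-1)v(X_m)=p^{-m}$.

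The ring of integers of $\widetilde{\mathbf E}$ is the completed direct sum of $k[[X]]$ and the $\gamma$-stable modules
$$(1+X_m)^i\,k[[X_{m-1}]],\qquad m\ge1,\ 0<i<p.$$
The resulting projections of $\widetilde{\mathbf E}$ are $\mathbf E_0$-linear and preserve integers. So they lower valuations by at most $v(X)$. Let $R$ be the projection to $\mathbf E_0$. For $y\in\mathbf E_{m-1}$ we have
$$(\gamma-1)\bigl((1+X_m)^iy\bigr)=(1+X_m)^i\bigl(((1+X_{m-1})^i-1)\gamma y+(\gamma-1)y\bigr).$$
The first term in the bracket dominates. Thus $\gamma-1$ is bijective on $(1+X_m)^i\mathbf E_{m-1}$ and raises valuations there by exactly $v(X_{m-1})$. Let $Q$ be the sum of the inverses, extended by zero on $\mathbf E_0$. Then $R$ and $Q$ satisfy the asserted estimates with $v$ in place of $w$, and ii. holds without an error term.

By (1), the elements $[X^a]$, $a\in\mathbf Z[1/p]$, are $v_\rho$-orthogonal over $L$ and span a dense subspace of $B_J^H$. Let $P$ be a $k$-linear operator on $\widetilde{\mathbf E}$ which raises $v$ by at least $c$. Lift it by $\widetilde P[X^a]=[P(X^a)]$. Then $\widetilde P$ raises $v_\rho$ by at least $c\rho$, and (1) gives
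$$v_\rho(\widetilde P[y]-[Py])\ge1+\rho\,(v(y)+c)\qquad(y\in\widetilde{\mathbf E}).$$
So lifting respects sums and products, up to errors which gain a further $1/\rho\ge10$ in $w$. The lift of $\gamma$ is $\gamma$. The lifts of $R$ and $Q$ therefore have the required properties. ∎

## 2. Characters near the boundary

Let $\chi_{LT}$ be the Lubin–Tate character of $L$ for the prime element $p$, and put $\ell=p^{-1}\log\chi_{LT}:G_L\to o_L$. Fix a $\mathbf Z_p$-basis $e_i$ of $o_L$, with dual basis $e_i^*$ under the trace form. Put
$$\kappa_i={\rm Tr}(e_i^*\ell),\qquad\kappa={\rm Tr}\,\ell=p^{-1}\log\chi_{\rm cyc}.$$

We consider continuous characters $\psi:G_L\to A^\times$ which are congruent to an $o^\times$-valued character modulo topologically nilpotent elements. By local class field theory,
$$\psi=\psi_0\prod_i(1+T_i)^{\kappa_i}$$
with $\psi_0$ tamely ramified and the $T_i\in A$ topologically nilpotent. For $\sigma:L\to E$ put
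$$Y_\sigma=\sum_i\sigma(e_i^*)T_i,\qquad\theta_\sigma=p^{-1}\sum_i\sigma(e_i^*)\log(1+T_i).$$
The element $\theta_\sigma$ is the Hodge–Tate–Sen weight of $\psi$ at $\sigma$. The curve of [ST] is the locus in the polydisc with coordinates $T_i$ where all weights but one vanish.

**Proposition 2.1:** *Suppose that $Y_\sigma$ is a unit and that, for all $\rho\in J$ and all $i$,*
$$v(T_i)\ge0.65\,\rho,\qquad v(Y_\sigma^{-1})\ge-0.7\,\rho.\tag{2}$$
*Then $H^0(L,M_\sigma(\psi))=H^1(L,M_\sigma(\psi))=0$. A cocycle which is $O(a)$ is the coboundary of an element $O(a-1)$.*

Proof: Let $u\in M_\sigma^\times$ satisfy $w(u)+w(u^{-1})=0$. Multiplication by $u$ shifts $w$ by a constant and replaces $\psi$ by the cocycle $h\mapsto\psi(h)h(u)/u$. We make several such changes.

*The tame part.* Write $\psi_0=\eta\cdot\sigma\omega^j$, where $\eta$ is unramified and $\omega$ is the Kummer character of $p^{1/(q-1)}$, with $q=\#k$. The character $\eta$ comes from one with values in $o[[T]]^\times$. By Hilbert 90 it is trivialized by a unit of $o[[T]]\widehat\otimes_{o_L}W(\overline k)$.

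Choose $x\in C^\flat$ with $x^\sharp=p^{1/(q-1)}$. Then $h[x]/[x]\in\omega(h)[\varepsilon]^{\mathbf Z_p}$, and $[\varepsilon]=1+O(1)$. So we may replace $\psi_0$ by a cocycle $1+O(1)$.

*The wild part.* For $1\ne\tau\in{\rm Gal}(L/\mathbf Q_p)$ we have $C(\tau\chi_{LT})\cong C$ ([Ser] III, Appendix). Hence $\tau\ell$ is a coboundary in $C$. It follows that
$$\kappa_i(h)-e_i^*\kappa(h)=(h-1)y_i\qquad\text{for some }y_i\in C.$$
The left side is integral. By Ax's theorem ([Ax]) we may change $y_i$ by an element of $L$ so that
$$v(y_i)\ge-p/(p-1)^2\ge-5/16.$$
Choose $x_i\in C^\flat$ with $x_i^\sharp=y_i$. The two inequalities (1) give
$$[x_i]=O(-5/16),\qquad(h-1)[x_i]=\kappa_i(h)-e_i^*\kappa(h)+O(11/16).$$
The element $u=1-\sum T_i[x_i]$ is $1+O(0.3375)$, and
$$h(u)/u=1-\sum_iT_i\kappa_i(h)+\kappa(h)Y_\sigma+O(0.9875).$$
Also $\prod(1+T_i)^{\kappa_i}=1+\sum T_i\kappa_i+O(1.3)$. So we have replaced $\psi$ by a cocycle
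$$c_h=1+\kappa(h)Y_\sigma+O(0.9875).$$
We have $\kappa|H=0$ and $\kappa(\gamma)\equiv1\bmod p$. By Lemma 1.1 we may therefore assume that $c|H=1$, so that $c$ has values in $M_\sigma^H$, and that $c_\gamma=1+Y_\sigma+O(0.98)$.

*Inversion.* On $M_\sigma^H$ we have $c_\gamma\gamma-1=c_\gamma N$, where
$$N=(\gamma-1)+Y_\sigma+O(0.98).$$
Put $P=Y_\sigma^{-1}R+Q=O(-0.95)$. By Lemma 1.2,
$$NP=1+Y_\sigma^{-1}(\gamma-1)R+Y_\sigma Q+O(0.03)=1+O(0.03).$$
Likewise $PN=1+O(0.03)$. Hence $c_\gamma\gamma-1$ has an inverse which is $O(-0.95)$. In particular $H^0=0$.

Let $f=O(a)$ be a cocycle. Subtracting the coboundary of an element $O(a-1)$, we can make it vanish first on $H$, by Lemma 1.1, and then on $\gamma$. Since $G_L/H$ is abelian,
$$(c_\gamma\gamma-1)f(h)=(c_hh-1)f(\gamma)=0$$
for every $h$. Thus $f=0$. ∎

## 3. A decomposition of local Galois cohomology

Let $\psi$ be a family of characters as above, over a reduced affinoid space or an open subset of a polydisc. At a point $x$ put $t(x)=\min_iv(T_i(x))$. We always have $v(Y_\sigma(x))\ge t(x)$.

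A crystalline character has $t\ge1$. So on the locus $t<1/20$ no $\psi_x$ is crystalline, and $H^0(L,\psi_x)=H^2(L,\psi_x)=0$. Over an affinoid algebra, Galois cohomology is a perfect complex and commutes with base change ([Pot] §1). On this locus the groups $H^1(L,\psi_x)$ are therefore the fibres of a vector bundle $\mathcal H$ of rank $d$. Its sections over an affinoid are $H^1(L,A(\psi))$.

**Definition 3.1:** *The embedding $\sigma$ is dominant at $x$ if $t(x)<1/20$ and $v(Y_\sigma(x))<1.05\,t(x)$.*

This is an open condition on $x$.

**Proposition 3.2:** *i. On the locus where $\tau$ and $\tau\varphi^{-1}$ are dominant there is an idempotent endomorphism $\pi_\tau$ of $\mathcal H$, compatible with pullback. Where all embeddings are dominant, the $\pi_\tau$ are orthogonal and have sum $1$.*

*ii. There is an integer $c$, depending only on $p$, with the following property. Let $x$ be a classical point at which all embeddings are dominant and $t(x)\in p^{\mathbf Z}/(p-1)$. Then $p^c\pi_\tau$ preserves the set of classes in $H^1(L,\psi_x)$ represented by integral cocycles.*

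Proof: i. We have
$$\mathcal B:=A\,\widehat\otimes_{\mathbf Q_p}B_{J^+}=\prod_\tau A\,\widehat\otimes_{\tau,L}B_{J^+}.$$
Let $1_\tau$ be the corresponding idempotents. Frobenius carries the $\tau$-component to the $\tau\varphi^{-1}$-component. So $\partial:\mathcal B\to\bigoplus M_\sigma$ has components
$$\partial_\sigma b=b_\sigma|_J-\varphi(b_{\sigma\varphi}|_{pJ}).$$

Let $\Delta$ be a set of embeddings satisfying the hypotheses of Prop. 2.1. Let $\mathcal B_\Delta$ be the subalgebra defined by $\partial_\sigma b=0$ for all $\sigma\notin\Delta$. The sequence (a) splits as a sequence of Banach spaces, and hence so does
$$0\to A\to\mathcal B_\Delta\to\bigoplus_{\sigma\in\Delta}M_\sigma\to0.$$
Prop. 2.1 now gives
$$H^1(L,A(\psi))\xrightarrow{\ \cong\ }H^1(L,\mathcal B_\Delta(\psi)).$$
If $\tau,\tau\varphi^{-1}\in\Delta$, then $1_\tau\in\mathcal B_\Delta$, and we define $\pi_\tau$ as multiplication by $1_\tau$. By functoriality this is compatible with enlarging $\Delta$, shrinking $J$, and changing $A$.

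If $\sigma$ is dominant at $x$, then (2) holds strictly at $x$ for $\rho=1.5\,t(x)$. It therefore holds on an affinoid neighbourhood of $x$, for an interval $J$ containing $1.5\,t(y)$ for every $y$ in that neighbourhood. At a classical point $y$, the resulting idempotent specializes to the one constructed from $\psi_y$ and $J=\{1.5\,t(y)\}$. So the local constructions glue.

ii. Take $J=\{1.5\,t(x)\}$. For all the points in question, the maps $\partial$ of (a) are isometrically isomorphic to one another through powers of $\varphi$. They therefore have linear sections $s$ of a common norm.

Let $f$ be an integral cocycle. The $1_\tau$ are integral because $L$ is unramified. By Prop. 2.1, $\partial(1_\tau f)=dm$ with $m=O(-1)$. Then $1_\tau f-d(s(m))$ has values in $A$, represents $\pi_\tau f$, and is uniformly bounded. ∎

Now let $x$ be a classical point with $t(x)<1/20$, and suppose that $\theta_\sigma(x)$ is a positive integer. By the theorems of Tate and Sen, $H^0(L,\psi_x\otimes_{\sigma,L}B_{\rm dR}/B_{\rm dR}^+)$ is a line. Since $\psi_x$ is not crystalline, the connecting map of
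$$0\to\mathbf Q_p\to B_e\to B_{\rm dR}/B_{\rm dR}^+\to0$$
is injective. We denote the image of this line by $\exp_\sigma(x)\subset H^1(L,\psi_x)$. If $\psi_x$ is de Rham, then [BK] 3.8.4 gives
$$H^1_f(L,\psi_x)=\bigoplus_{\theta_\sigma(x)>0}\exp_\sigma(x).\tag{3}$$

**Lemma 3.3:** *Suppose that all embeddings are dominant at $x$ and that $1.5\,t(x)<p^{-n}<1.5\,p\,t(x)$. Then $\exp_\sigma(x)$ lies in the image of $\pi_{\sigma\varphi^{-n}}$.*

Proof: The line is spanned by the class of $db$, where $b\in\psi_x\otimes B_e$ has its polar part in the $\sigma$-component. Take $J=\{1.5\,t(x)\}$ and view $b$ in $\mathcal B[1/\mathbf t]$. The map $\varphi^{-n}$ of (b) fixes $b$ and carries the $\tau$-component to the $\tau\varphi^n$-component. For $\tau=\sigma\varphi^{-n}$ we therefore have $(1-1_\tau)b\in\mathcal B$. So $(1-1_\tau)db$ is a coboundary. ∎

The next lemma needs no dominance.

**Lemma 3.4:** *Let $Z$ be a reduced affinoid on which $t<1/20$ and $\theta_\sigma$ is a constant integer $n\ge1$. Given a classical point $x\in Z$, there is a section $f$ of $\mathcal H$ with $f(x)\ne0$ and $f(y)\in\exp_\sigma(y)$ for all classical $y\in Z$.*

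Proof: Let $A=\mathcal O(Z)$. Over a suitable finite Galois extension $L'/L$, the character $\psi\chi_{\rm cyc}^{-n}$ is the product of an unramified character and
$$\exp\Bigl(p\sum_{\tau\ne\sigma}(\theta_\tau-n)\,\tau\ell\Bigr).$$
In $A\widehat\otimes_{\sigma,L}C$, each $\tau\ell$ with $\tau\neq\sigma$ is the coboundary of an element of $C$. We can make these elements arbitrarily small by subtracting algebraic elements and enlarging $L'$. Exponentiating, we see that $\psi\chi_{\rm cyc}^{-n}$ becomes trivial in $A\widehat\otimes_{\sigma,L}C$ on $G_{L'}$.

The $G_{L'}$-module $A(\psi)\widehat\otimes_{\sigma,L}\,\mathbf t^{-n}B_{\rm dR}^+/B_{\rm dR}^+$ thus has the quotient $A\widehat\otimes C$. The kernel is filtered by the $A\widehat\otimes C(j)$ with $0<j<n$, which have no cohomology ([Tat] §3). So $1$ lifts to a $G_{L'}$-invariant element $e$. For some $a\in L'$, the $G_L$-invariant element ${\rm Tr}_{L'/L}(ae)$ is nonzero at $x$. Let $f$ be its image under the connecting map coming from the sequence of Banach spaces
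$$0\to\mathbf Q_p\to B_e\cap\mathbf t^{-n}B_{\rm dR}^+\to\mathbf t^{-n}B_{\rm dR}^+/B_{\rm dR}^+\to0.\qquad∎$$

## 4. Continuation along character varieties

We return to $F$ and an arbitrary algebraic Hecke character $\lambda:G_F\to o^\times$. The set $\Sigma$ of embeddings $F\to E$ is the disjoint union of sets $\Sigma_{\mathfrak p}$ of size $d_{\mathfrak p}=[F_{\mathfrak p}:\mathbf Q_p]$, for $\mathfrak p\mid p$. Each $\Sigma_{\mathfrak p}$ is a cycle under $\sigma\mapsto\sigma\varphi$.

Let $\Lambda=o[[\Gamma]]$, and let $\mathcal X$ be the open polydisc of characters of $\Gamma$. For $x\in\mathcal X$ let $\lambda_x$ be the corresponding twist of $\lambda$. Restricting this family to $F_{\mathfrak p}$ gives functions $T_{\mathfrak p,i}$, $t_{\mathfrak p}$, $Y_\sigma$, $\theta_\sigma$ and a bundle $\mathcal H_{\mathfrak p}$.

The inertia groups generate an open subgroup $\Gamma'\subset\Gamma$. Through the maps $\ell$ it is a quotient of $o_F\otimes\mathbf Z_p$. By class field theory, the trace form identifies ${\rm Hom}(\Gamma',\mathbf Z_p)$ with the annihilator $S\subset o_F\otimes\mathbf Z_p$ of the logarithms of the global units. This is a direct summand of rank $r\ge g+1$, and it contains $1$.

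Choose a basis $a_j$ of $S$, with dual basis $\gamma_j$ of $\Gamma'$. The $X_j=\gamma_j-1$ are coordinates on the polydisc $\mathcal X'$ of characters of $\Gamma'$, and $\mathcal X\to\mathcal X'$ is finite étale. The $T_{\mathfrak p,i}$ lie in the maximal ideal of $o[[X_1,\dots,X_r]]$. From the definitions,
$$Y_\sigma\equiv y_\sigma(X):=\sum_j\sigma(a_j)X_j\pmod{\varpi,\ \text{degree }2},\tag{4}$$
$$\theta_\sigma=k_\sigma+p^{-1}\sum_j\sigma(a_j)\log(1+X_j).\tag{5}$$

Our standing assumption on $F$ is used only in the following lemma.

**Lemma 4.1:** *Modulo $\varpi$, the linear forms $y_\sigma$ are nonzero and pairwise non-proportional.*

Proof: Since $1\in S$, it suffices to show that the maps $\sigma:S\to\overline{\mathbf F}_p$ are distinct. They span a space of dimension $r$, so there are more than $g$ distinct ones among them.

If $F$ is Galois, then ${\rm Gal}(F/\mathbf Q)$ preserves $S$ and is transitive on $\Sigma$. If $p$ is inert, then the Frobenius of $\overline{\mathbf F}_p$ is transitive on $\Sigma$. In both cases all these maps occur with the same multiplicity, which must be $1$ since $\#\Sigma=2g$.

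If $F$ is a CM field, then $S$ contains the minus part of $o_F\otimes\mathbf Z_p$. This separates the embeddings modulo $p$, because $p$ is odd. ∎

Let $U\subset\mathcal X$ be the open set on which every $\sigma\in\Sigma$ is dominant. It contains the following domains.

Let $\xi:\Gamma\to\mathbf Z_p$ be surjective and ramified at every $\mathfrak p\mid p$. On $o_{F_{\mathfrak p}}$ it has the form $p^{n_{\mathfrak p}}{\rm Tr}(\alpha_{\mathfrak p}\,\cdot\,)$ with $\alpha_{\mathfrak p}$ a unit. Choose a basis $\beta_j$ of $\Gamma$ with $\xi(\beta_1)=1$ and $\xi(\beta_j)=0$ for $j>1$. Choose a power $N$ of $p$ larger than all $p^{n_{\mathfrak p}}$, and a rational $\epsilon>0$ with $N\epsilon\le\min(v(\varpi),1/20)$. Define $\mathcal D_\xi\subset\mathcal X$ by
$$\beta_1\mapsto1+T,\qquad\beta_j\mapsto1+T^Nz_j\quad(j>1),\qquad0<v(T)\le\epsilon,\quad v(z_j)\ge0.$$
On this domain $T_{\mathfrak p,i}\equiv{\rm Tr}(\alpha_{\mathfrak p}e_i)T^{p^{n_{\mathfrak p}}}$ modulo $\varpi$ and higher powers of $T$. Therefore
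$$t_{\mathfrak p}=v(Y_\sigma)=p^{n_{\mathfrak p}}v(T)\qquad(\sigma\in\Sigma_{\mathfrak p}),\tag{6}$$
and $\mathcal D_\xi\subset U$.

**Lemma 4.2:** *The space $U$ is connected, and on it the image $\mathcal L_\sigma$ of each $\pi_\sigma$ is a line bundle.*

Proof: The set $U$ is the preimage of an open set $U'\subset\mathcal X'$. Let $x\in U'$ be classical, and let $x_s$ be the Gauss point of the ball $v(X_j-X_j(x))\ge s$. By (4) and Lemma 4.1,
$$v(Y_\sigma(x_s))=\min(v(Y_\sigma(x)),s),\qquad t_{\mathfrak p}(x_s)=\min(t_{\mathfrak p}(x),s).$$
So the path $x_s$, $0<s\le\infty$, stays in $U'$. For small $s$ it coincides with the path $0_s$ centred at the origin. Thus $U'$ is connected.

In suitable bases, $\mathcal X\to\mathcal X'$ is a product of maps $Z\mapsto(1+Z)^{p^e}-1$. For small $s$ the preimage of the ball with Gauss point $0_s$ is a closed polydisc, so $0_s$ has just one preimage. Every component of $U$ surjects onto $U'$. Hence $U$ is connected.

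Take a finite order character in some $\mathcal D_\xi$, and multiply it by a high power of the pro-$p$ part of $\chi_{\rm cyc}$. At this point (6) still holds, and all weights are positive integers. By Lemma 3.3 every $\pi_\sigma$ is nonzero there. So every $\pi_\sigma$ has rank one there, and hence on all of $U$. ∎

Let $G$ be the Galois group of the maximal extension of $F$ unramified outside $p$ and the conductor of $\lambda$. Put $P_x=\bigoplus_{\mathfrak p\mid p}H^1(F_{\mathfrak p},\lambda_x)$. We say that a property holds for *generic* $x$ if it holds outside the zero set of a nonzero element of $\Lambda$.

**Lemma 4.3:** *There are classes $c_1,\dots,c_g$ in the $G$-cohomology of the universal twist of $\lambda$ over $\Lambda$ such that the following hold for generic $x$.*

*i. The $c_i(x)$ form a basis of $H^1(G,\lambda_x)$.*

*ii. This space maps isomorphically onto a subspace $W_x\subset P_x$, whose annihilator is the corresponding space for $\lambda_x^{-1}\chi_{\rm cyc}$.*

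*iii. The local cohomology vanishes at the ramified primes not above $p$.*

Proof: Since $\Gamma$ is the maximal torsion-free abelian pro-$p$ quotient of $G_F$, the family contains $\eta\chi_{\rm cyc}^2$ for some $\eta$ of finite order. We have $H^2(G,\eta\chi_{\rm cyc}^2)=0$, because $H^2$ with coefficients in $\mathbf Q_p(2)$ vanishes for the rings of $S$-integers of all number fields ([Sou]).

The cohomology over $\Lambda$ is a perfect complex in degrees $[0,2]$ and commutes with specialization ([Nek] Ch. 4). So $H^0$ and $H^2$ vanish generically. Tate's Euler characteristic formula then gives i.

The same holds for the dual family. Assertion iii. holds because no finite prime splits completely in the cyclotomic $\mathbf Z_p$-extension. Now ii. is Poitou–Tate duality. ∎

A subset $\Phi\subset\Sigma$ is *transversal at* a classical point $x\in U$ if the vectors $c_i(x)$ and the lines $\mathcal L_\sigma(x)$, $\sigma\in\Phi$, are linearly independent in $P_x$. It is *transversal* if this holds at some $x$. Since $U$ is smooth and connected, it then holds outside a nowhere dense analytic subset of $U$.

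**Theorem 4.4:** *Whether $\Phi$ is transversal depends only on the numbers $\#(\Phi\cap\Sigma_{\mathfrak p})$.*

Proof: Any subset of a cycle can be carried to any other subset of the same size by repeatedly moving one element one step backwards to a vacant place. So suppose that $\Phi$ is transversal, that $\nu\varphi\in\Phi$, and that $\nu\notin\Phi$. Put $\Phi_0=\Phi\smallsetminus\{\nu\varphi\}$. It suffices to show that $\Phi_0\cup\{\nu\}$ is transversal.

*Step 1: a curve joining two conductors.* Put $s_m=1/(p^{m-1}(p-1))$. Fix $m$ with $s_m<\min(1/20,v(\varpi)/2)$, and let $\sigma=\nu\varphi^m$. By Lemma 4.1 there are integral vectors $b,b'\in\overline{\mathbf Q}_p^{\,r}$ with
$$y_\nu(b)=0,\qquad y_\tau(b)\text{ a unit for all }\tau\ne\nu,\qquad y_\nu(b')=1.\tag{7}$$
Let $n_0\ge1$ be an integer. We study the equation $\theta_\sigma=n_0$ on the surface
$$X=T(b+zb'),\qquad s_{m+1}<t:=v(T)<s_m,\qquad v(z)\ge0.$$
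By (5), after multiplication by $p^{m+1}T^{-p^m}$ it reads
$$p^{m+1}T^{-p^m}(k_\sigma-n_0)+\sum_{n\ge1}(-1)^{n-1}\frac{p^m}{n}\,T^{n-p^m}\sum_j\sigma(a_j)(b_j+zb_j')^n=0.\tag{8}$$

The first term has valuation at least $3/4$. The factor in front of the $n$-th inner sum has valuation
$$\mu_n(t)=m-v(n)+(n-p^m)t.$$
On $[s_{m+1},s_m]$ the functions $\mu_n$ tend uniformly to infinity. They are strictly positive, with three exceptions: $\mu_{p^m}=0$, $\mu_{p^{m-1}}(s_m)=0$, and $\mu_{p^{m+1}}(s_{m+1})=0$. For $n=p^i$ the inner sum satisfies
$$\sum_j\sigma(a_j)(b_j+zb_j')^{p^i}\equiv y_{\sigma\varphi^{-i}}(b+zb')^{p^i}\pmod p.\tag{9}$$
For $i=m$ the right side is $z^{p^m}$.

Let $s_{m+1}<t'<t''<s_m$ be rational. Over the annulus $t'\le t\le t''$, the left side of (8) is $z^{p^m}$ plus a function of norm less than $1$. By Weierstrass preparation, (8) defines a curve which is finite and flat over this annulus, and $v(z)>0$ on it. By (4) and (7), on the whole curve we have $t_{\mathfrak p}=t$ for all $\mathfrak p$, and $v(Y_\tau)=t$ for all $\tau\ne\nu$. Thus *every embedding other than $\nu$ is dominant on the whole curve.*

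*Step 2: the two ends.* By (7) and (9), the inner sums for $n=p^{m-1}$ and $n=p^{m+1}$ are units on the curve. If $t''$ is close enough to $s_m$, equation (8) therefore forces
$$p^mv(z)=\mu_{p^{m-1}}(t'')\qquad\text{over }t=t''.$$
This tends to $0$ as $t''\to s_m$. In the same way $v(z)$ is arbitrarily small over $t=t'$ if $t'$ is close to $s_{m+1}$.

We fix $t',t''$, independently of $b,b',n_0$, so that $v(z)<t/20$ at both ends. There $v(Y_\nu)=t+v(z)$, so *both ends lie in $U'$.* Since $1<1.5\,p/(p-1)<p$, we may also arrange that
$$1.5\,t''<p^{-(m-1)}<1.5\,p\,t'',\qquad1.5\,t'<p^{-m}<1.5\,p\,t'.$$
On the pullback of the curve to $\mathcal X$, Lemmas 3.3 and 4.2 now give
$$\exp_\sigma=\mathcal L_{\nu\varphi}\ \text{ over }t=t'',\qquad\exp_\sigma=\mathcal L_\nu\ \text{ over }t=t'.\tag{10}$$

*Step 3: choice of the curve.* Start with $n_0=1$ and a classical point $x_0\in U$ on the end $t=t''$. Since $d\theta_\sigma\ne0$, the points where $\theta_\sigma$ is a positive integer are Zariski dense in every small polydisc around $x_0$. So there is such a point $x$, arbitrarily close to $x_0$, at which $\Phi$ is transversal.

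Keeping $T$ and $b'$ fixed, we can write $X(x)=T(b+zb')$ with slightly changed $b$ and $z$, in such a way that (7) still holds. We use this $b$ and $n_0=\theta_\sigma(x)$. Let $Z$ be a reduced irreducible component through $x$ of the pullback of the curve to $\mathcal X$. It is an affinoid curve, and it surjects onto the annulus.

*Step 4: continuation.* The set $\Phi_0$ contains neither $\nu$ nor $\nu\varphi$. So for $\tau\in\Phi_0$, both $\tau$ and $\tau\varphi^{-1}$ are dominant on all of $Z$, and $\pi_\tau$ is defined there. Choose a section $f_\tau$ of its image with $f_\tau(x)\ne0$. Let $f$ be the section given by Lemma 3.4. Consider the section
$$c_1\wedge\dots\wedge c_g\wedge f\wedge\bigwedge_{\tau\in\Phi_0}f_\tau$$
of an exterior power of $\bigoplus\mathcal H_{\mathfrak p}$ on $Z$. It is nonzero at $x$, by (10) and the transversality of $\Phi$. It therefore has only finitely many zeros, and is nonzero at some classical point over $t=t'$. By (10), $\Phi_0\cup\{\nu\}$ is transversal at that point. ∎

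## 5. Logarithms of units

It remains to find one transversal set of each relevant size. If $p$ is inert this is immediate, because the $\mathcal L_\sigma(x)$ span $P_x$. In general we use two results from transcendence theory.

- The $p$-adic logarithm is injective on $o_M^\times\otimes\overline{\mathbf Q}$ for every number field $M$ (Baker–Brumer, [Bru]).
- Suppose the entries of an $a\times b$ matrix are $\overline{\mathbf Q}$-linear combinations of $p$-adic logarithms of algebraic numbers, and are linearly independent over $\overline{\mathbf Q}$. Then its rank is at least $ab/(a+b)$ (Roy, [Roy] §4, extending Waldschmidt, [Wal]).

For a set $I$ of primes above $p$, let $P_{I,x}\subset P_x$ be the sum of the corresponding summands, and put $d_I=\sum_{\mathfrak p\in I}d_{\mathfrak p}$.

**Lemma 5.1:** *If $d_I\le g$, then for generic $x$ the projection $W_x\to P_{I,x}$ has rank at least $d_I/2$.*

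Proof: Extend each $\sigma\in\Sigma$ to $\tilde\sigma\in{\rm Gal}(\overline{\mathbf Q}/\mathbf Q)$. Let $\widetilde F$ be the Galois closure of $F$. The character $h\mapsto\lambda_x(\tilde\sigma^{-1}h\tilde\sigma)$ of $G_{\widetilde F}$ has weight $\theta_\sigma(x)$ at the fixed embedding. By (5) and Lemma 4.1, these $2g$ characters are pairwise distinct for generic $x$.

The points with $\lambda_x=\eta\chi_{\rm cyc}$ and $\eta$ of finite order form a coset of the torsion subgroup of $\mathcal X$. They are therefore Zariski dense in ${\rm Spec}\,\Lambda$. By semicontinuity it suffices to prove the bound at a generic point of this kind, with $\eta\ne1$.

By Dirichlet's theorem, the units of the splitting field of $\eta$, tensored with $\overline{\mathbf Q}$, have an $\eta^{-1}$-eigenspace of dimension $g$. Let $u_1,\dots,u_g$ be a basis. Their Kummer classes span $W_x$. For $\sigma\in\Sigma_{\mathfrak p}$, the linear form $u\mapsto\log\tilde\sigma u$ factors through localization at $\mathfrak p$. So the rank in question is at least that of the $d_I\times g$ matrix $(\log\tilde\sigma u_i)$.

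For different $\sigma$, the elements $\tilde\sigma u_i$ lie in different eigenspaces of $G_{\widetilde F}$. They are therefore linearly independent, and by Baker–Brumer so are their logarithms. By Roy's theorem the rank is at least $d_Ig/(d_I+g)\ge d_I/2$. ∎

**Proposition 5.2:** *Every $\Phi$ with $\#(\Phi\cap\Sigma_{\mathfrak p})\le d_{\mathfrak p}/2$ for all $\mathfrak p$ is transversal.*

Proof: Take a generic classical point $x\in U$ and omit it from the notation. We claim that for every $I$ the map $P_I\to P/W$ has rank at least $d_I/2$.

If $d_I\le g$, this map is the transpose of the projection in Lemma 5.1 for the dual family. If $d_I\ge g$, apply the lemma to the complement of $I$. It gives
$$\dim(W\cap P_I)\le g-(2g-d_I)/2=d_I/2.$$
This proves the claim.

Rado's theorem ([Rad]) concerns finite families of vectors $V_{\mathfrak p}$ and integers $m_{\mathfrak p}$. It says that one can choose $m_{\mathfrak p}$ vectors from each $V_{\mathfrak p}$, all linearly independent, provided that $\bigcup_{\mathfrak p\in I}V_{\mathfrak p}$ spans a space of dimension at least $\sum_{\mathfrak p\in I}m_{\mathfrak p}$ for every $I$.

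Apply this in $P/W$ to generators of the lines $\mathcal L_\sigma$, $\sigma\in\Sigma_{\mathfrak p}$, with $m_{\mathfrak p}=\#(\Phi\cap\Sigma_{\mathfrak p})$. We obtain a transversal set with the same local sizes as $\Phi$. Now use Thm. 4.4. ∎

## 6. Selmer groups

A nonzero analytic function, such as a logarithm, can vanish at all characters of finite order. The following lemma shows that a bounded one cannot.

Fix a domain $\mathcal D_\xi$. For $b\in(N\mathbf Z_p)^{r-1}$ let $\xi_b:\Gamma\to\mathbf Z_p$ send $\beta_1$ to $1$ and $\beta_j$ to $b_j$. The $\xi_b$ form a compact open neighbourhood of $\xi$ in $\mathbf P^{r-1}(\mathbf Q_p)$. If $\zeta$ is a root of unity of large order $p^m$, then the character $\zeta^{\xi_b}$ lies in $\mathcal D_\xi$.

**Lemma 6.1:** *Let $D\ne0$ be a bounded analytic function on $\mathcal D_\xi$, defined over $E$.*

*i. $D$ vanishes at only $O(p^{(r-1)m})$ of the characters $\zeta^{\xi_b}$ of order $p^m$.*

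*ii. For $b$ in an open set of full measure, $D(\zeta^{\xi_b})=0$ for only finitely many $\zeta$.*

Proof: Write $D=\sum_{i\in\mathbf Z}D_i(z)T^i$ with $D_i\in E\langle z_2,\dots,z_r\rangle$. The Gauss norms of the $D_i$ are bounded and $E$ is discretely valued, so we may assume that their maximum is $1$. Let $i_0$ be the least index at which it is attained. For all sufficiently small $v(T)>0$, the series $f=T^{-i_0}D(T,z)$ is integral, and its reduction is the fixed nonzero polynomial $\overline D_{i_0}$. Let $e$ be the degree of this polynomial.

Let $\Omega\subset o_C$ be a set of $s$ elements, and put $q(z)=\prod_{a\in\Omega}(z-a)$. The number of zeros of $f$ in $\Omega^{r-1}$ is the dimension of the cokernel of $f$ on $C[z]/(q(z_2),\dots,q(z_r))$. This is at most the dimension of
$$\overline{\mathbf F}_p[z]/(\overline q(z_2),\dots,\overline q(z_r),\overline D_{i_0}).$$
The latter ring is spanned by the monomials with all exponents less than $s$ which are not divisible by the leading monomial of $\overline D_{i_0}$. There are at most $es^{r-2}$ of them.

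Take $T=\zeta-1$ and $\Omega=\{(\zeta^a-1)/T^N:a\in N\mathbf Z_p\}$. For each $\zeta$ of order $p^m$ we find only $O(p^{(r-2)m})$ classes $b\bmod p^m$ with $D(\zeta^{\xi_b})=0$. This proves i.

It also shows that the closed set of those $b$ for which $T\mapsto D((1+T)^{\xi_b})$ vanishes identically has measure zero. For any other $b$, the first paragraph applies to this bounded function of $T$ alone. It has no zeros with $v(T)$ small. This proves ii. ∎

**Theorem 6.2:** *For almost all $\chi$, the point $\chi$ lies in $U$, the conclusions of Lemma 4.3 hold at $\chi$, and*
$$W_\chi\cap\bigoplus_{\sigma\in\Phi}\exp_\sigma(\chi)=0$$
*for every $\Phi\subset\{\sigma:k_\sigma>0\}$ which contains at most half of each $\Sigma_{\mathfrak p}$. If $p$ is inert, there are $O(p^{(r-1)n})$ exceptions of order dividing $p^n$.*

Proof: Let $h$ lie in the commutator subgroup of $G_{F_{\mathfrak p}}$. Evaluation of cocycles at $h$ is a linear form on $\mathcal H_{\mathfrak p}$. These forms span the dual of every fibre, because a nontrivial character of an abelian group has no cohomology. Moreover, the fibres of $\mathcal H_{\mathfrak p}$ are spanned by local classes defined over $\Lambda$, because the local $H^2$ vanishes on $U$.

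Let $\Psi\subset\Sigma$ contain at most half of each $\Sigma_{\mathfrak p}$. It is transversal by Prop. 5.2. So we can choose local classes $f_\sigma$ over $\Lambda$, for $\sigma\in\Psi$, and $g+\#\Psi$ evaluation forms, such that the determinant $D_\Psi$ of these forms on the sections $c_i$ and $\pi_\sigma f_\sigma$ is a nonzero function on $U$.

Let $D$ be the product of all the $D_\Psi$ and of a nonzero element of $\Lambda$ which vanishes wherever Lemma 4.3 fails. Since $U$ is smooth and connected, $D$ is nonzero on every $\mathcal D_\xi$.

By (6) and Prop. 3.2.ii, $D$ is bounded on the subsets $v(T)=s_m$ of $\mathcal D_\xi$, uniformly in $m$. By the maximum principle it is bounded on $\mathcal D_\xi$. So Lemma 6.1 applies.

The $\mathbf Z_p$-extensions which are unramified at some $\mathfrak p\mid p$ lie in finitely many proper linear subspaces of $\mathbf P^{r-1}(\mathbf Q_p)$. Hence finitely many of the neighbourhoods $\{\xi_b\}$ cover all but a set of arbitrarily small measure. It follows that $\chi$ lies in some $\mathcal D_\xi$, and $D(\chi)\ne0$, for almost all $\chi$. If $p$ is inert, every $\mathbf Z_p$-extension is ramified at $p$. Finitely many neighbourhoods then cover the whole space, and we get the sharper count.

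At such a $\chi$ all the sets $\Psi$ are transversal. By (6) and Lemma 3.3, $\bigoplus_{\sigma\in\Phi}\exp_\sigma(\chi)$ equals $\bigoplus_{\sigma\in\Psi}\mathcal L_\sigma(\chi)$, where $\Psi$ is obtained from $\Phi$ by rotating each cycle $\Sigma_{\mathfrak p}$. ∎

We can now prove the theorem stated in the introduction.

Proof of the main theorem: Put $\Phi=\{\sigma:k_\sigma>0\}$, and let $P_f\subset P_\chi$ be the sum of the local Bloch–Kato subspaces. For almost all $\chi$, Lemma 4.3 and (3) give
$$H^1_f(F,\lambda\chi)=W_\chi\cap P_f,\qquad P_f=\bigoplus_{\sigma\in\Phi}\exp_\sigma(\chi).$$
If $\Phi$ contains at most half of each $\Sigma_{\mathfrak p}$, the intersection is zero by Thm. 6.2.

If $\Phi$ contains at least half of each $\Sigma_{\mathfrak p}$, apply the first case to $\lambda^{-1}\chi_{\rm cyc}$, whose weights are $1-k_\sigma$. By local duality ([BK] 3.8) it gives $W_\chi^\perp\cap P_f^\perp=0$. Thus $W_\chi+P_f=P_\chi$, and the intersection has dimension $\#\Phi-g$. ∎

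**Corollary 6.3:** *Let $\mathcal A/F$ be an abelian variety with complex multiplication defined over $F$, whose potential reduction at every prime above $p$ is supersingular. Let $F_n$ be the fixed field of $\Gamma^{p^n}$.*

*i. For almost all $\chi$ we have $H^1_f(F,V_p\mathcal A\otimes\chi)=0$.*

*ii. The corank of ${\rm Sel}_{p^\infty}(\mathcal A/F_n)$ is $o([F_n:F])$. It is $O(p^{(r-1)n})$ if $p$ is inert in $F$.*

*iii. The Selmer coranks, and hence the Mordell–Weil ranks, are bounded in every $\mathbf Z_p$-extension belonging to an open set of full measure.*

Proof: The representation $V_p\mathcal A\otimes E$ is a sum of algebraic Hecke characters $\lambda$ with weights $0$ and $1$. By the Shimura–Taniyama formula, the proportion of weights of $\lambda$ equal to $1$ at $\mathfrak p$ is a slope of the reduction. So it is $1/2$, and the main theorem gives i.

The corank over a finite layer is the sum of the numbers $\dim H^1_f(F,\lambda\chi)$, taken over these $\lambda$ and the characters $\chi$ of the layer. These numbers are uniformly bounded, because the cohomology over $\Lambda$ is a perfect complex. So ii. and iii. follow from i. ∎

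This applies, for example, to every elliptic curve with complex multiplication by $\mathbf K$ over a Galois number field $F\supseteq\mathbf K$, at every prime $p\ge5$ which is inert in $\mathbf K$ and unramified in $F$. The extension $F/\mathbf K$ need not be abelian or solvable.

**Corollary 6.4:** *Let $\eta$ be a finite order character of $G_F$, and let $\Psi\subset\Sigma$ contain exactly half of each $\Sigma_{\mathfrak p}$. For $\eta\chi\ne1$ let $u_1,\dots,u_g$ be a basis of the $(\eta\chi)^{-1}$-eigenspace of the global units, as in Section 5. Then for almost all $\chi$*
$$\det\,(\log\tilde\sigma u_i)_{\sigma\in\Psi,\ 1\le i\le g}\ne0.$$

Proof: Take $\lambda=\eta\chi_{\rm cyc}$. For almost all $\chi$, the Kummer classes of the $u_i$ span $W_\chi$. For $\mathbf Q_p(1)$, the Bloch–Kato exponential is the usual exponential followed by the Kummer map ([BK] 3.10.1). So the common kernel of the forms $\log\tilde\sigma$, $\sigma\in\Psi$, on $P_\chi$ is $\bigoplus_{\sigma\notin\Psi}\exp_\sigma(\chi)$. Now apply Thm. 6.2. ∎

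When $p$ is inert, this says that *every* maximal minor of the $2g\times g$ regulator matrix is almost always nonzero. Leopoldt's conjecture for $\eta\chi$ asks only that one of them be nonzero.
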